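\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pf}{\noindent\textbf{Proof: }}

\begin{document}
\title{Virtual embeddings in hyperbolic right-angled Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every cubulated hyperbolic group is virtually a quasiconvex subgroup of a right-angled Coxeter group. We consider whether the Coxeter group can be taken to be hyperbolic. We show that this is possible if and only if the group virtually acts geometrically on a CAT(0) cube complex whose links have no induced 4-cycles. We then prove that the property is preserved by torsion-free hyperbolic combinations over cyclic subgroups, and that it holds for all cubulated 9-systolic groups. It therefore holds for hyperbolic limit groups, for $C'(1/8)$ groups and for random groups at density less than $1/9$. The question for arbitrary cubulated hyperbolic groups is not settled here.
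\end{abstract}

\section{Introduction}

Much of what is known about cubulated hyperbolic groups comes from embedding them in right-angled groups. By theorems of Agol \cite{Agol} and Haglund and Wise \cite{HW}, a hyperbolic group acting geometrically on a CAT(0) cube complex has a finite index subgroup that is a quasiconvex subgroup of a right-angled Coxeter group. Hyperbolicity is usually lost in this process, since the Coxeter group typically contains $\Z^2$.

We say that a group is HRC if it has a finite index subgroup isomorphic to a quasiconvex subgroup of a \emph{hyperbolic} right-angled Coxeter group. The classical examples are the hyperbolic surface groups, which Scott \cite{Scott} studied by means of the reflection group of a right-angled pentagon.

The problem of whether all cubulated hyperbolic groups are HRC arises in the work of Douba, Fl\'echelles, Weisman and Zhu \cite[\S1.2]{DFWZ}. They report knowing neither a procedure for replacing the ambient Coxeter group by a hyperbolic one, nor an obstruction to doing so. They also point out that the Haglund--Wise construction can produce a non-hyperbolic group even when it is applied to the Davis complex of a hyperbolic one.

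There are two difficulties. The Haglund--Wise group is defined by the crossing graph of the hyperplanes in a compact quotient of the cube complex, and is hyperbolic exactly when this graph has no induced 4-cycle. Such cycles may be present in the universal cover, and others may be created in the quotient. A large injectivity radius does not by itself exclude the latter, because hyperplanes are unbounded.

In \S2 we remove the second difficulty completely. Call a CAT(0) cube complex \emph{5-large} if no vertex link contains an induced 4-cycle.

\begin{theorem}\label{A}
A group is HRC if and only if it has a finite index subgroup acting geometrically on a 5-large CAT(0) cube complex.
\end{theorem}

The proof embeds the group in a larger hyperbolic group, with one reflection for each hyperplane, and applies Wise's Special Quotient Theorem to the larger group.

The first difficulty requires a change of cube complex. In \S2 we also give a criterion for making such a change, and in \S3 we use it to prove a combination theorem.

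\begin{theorem}\label{B}
Let $G$ be the fundamental group of a finite graph of groups with HRC vertex groups and cyclic edge groups. If $G$ is torsion-free and hyperbolic, then $G$ is HRC.
\end{theorem}

No compatibility is required between the actions of the vertex groups. In particular, an edge group may have different translation lengths on its two sides. In \S4 we apply the same criterion to simplicial negative curvature.

\begin{theorem}\label{C}
A cubulated 9-systolic group acts geometrically on a 5-large CAT(0) cube complex, and so is HRC.
\end{theorem}

Examples are collected in \S5. These results fall short of a solution of the general problem. In particular, we do not decide whether all $C'(1/6)$ groups, or all closed hyperbolic 3-manifold groups, are HRC.

\section{Cube complexes with 5-large links}

An action is \emph{geometric} if it is a proper cocompact action by automorphisms on a locally finite complex. A group is \emph{cubulated} if it acts geometrically on a CAT(0) cube complex. Distances are measured in the 1-skeleton, half-spaces are regarded as sets of vertices, and $N(h)$ is the carrier of the hyperplane $h$. We will use the Helly property: finitely many pairwise intersecting convex subcomplexes have a common vertex.

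For a simplicial graph $\Delta$, possibly infinite, $W(\Delta)$ is the group generated by involutions $s_a$, one for each vertex $a$, where $s_a$ and $s_b$ commute if $a$ and $b$ are adjacent. Its Davis complex $\Sigma(\Delta)$ is the CAT(0) cube complex whose 1-skeleton is the Cayley graph. Its cubes are the translates $wQ_\sigma$, where $\sigma$ is a finite clique of $\Delta$ and $Q_\sigma$ has vertex set $\langle s_a:a\in\sigma\rangle$. Each vertex link is the flag complex on $\Delta$. So if $\Delta$ has no induced 4-cycle, every convex subcomplex of $\Sigma(\Delta)$ is 5-large. See \cite{Davis}.

Let $X$ be a CAT(0) cube complex with base vertex $o$. Suppose that $\lambda$ assigns a vertex of $\Delta$ to each hyperplane of $X$, in such a way that crossing hyperplanes receive adjacent vertices. As in \cite{HW}, there is a cubical map $f_\lambda:X\to\Sigma(\Delta)$ given on vertices by
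$$f_\lambda(x)=s_{\lambda(h_1)}\cdots s_{\lambda(h_n)},$$
where $h_1,\dots,h_n$ are the hyperplanes crossed in turn by any edge path from $o$ to $x$.

\subsection{Known results}

We will use the following theorems.

\begin{enumerate}
\item[(F1)] (Gromov \cite{Gromov}.) A group acting geometrically on a 5-large CAT(0) cube complex is hyperbolic. If $\Delta$ is finite, $W(\Delta)$ is hyperbolic if and only if $\Delta$ has no induced 4-cycle.

\item[(F2)] (Haglund \cite[Theorem H]{Haglund}.) If a hyperbolic group acts geometrically on a CAT(0) cube complex, each quasiconvex subgroup acts cocompactly on a convex subcomplex. The convex hull of a $\kappa$-quasiconvex set of vertices lies in a neighbourhood of that set whose radius depends only on $\kappa$ and the complex.

\item[(F3)] (Agol \cite{Agol}, Haglund and Wise \cite{HW}.) Let a hyperbolic group act geometrically on a CAT(0) cube complex $X$. Its quasiconvex subgroups are separable. It has a finite index subgroup that acts freely and such that, whenever $h\neq k$ and $N(h)\cap N(k)\neq\emptyset$, no translate of $k$ equals $h$, and no translate of $k$ crosses $h$ unless $k$ does. We call such an action \emph{special}.

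\item[(F4)] (Wise \cite[Theorem 13.3]{Wise}.) A torsion-free hyperbolic group that is an amalgam or HNN extension of virtually cubulated hyperbolic groups over a quasiconvex subgroup is virtually cubulated.

\item[(F5)] (Wise's Special Quotient Theorem \cite[Chapter 12]{Wise}, together with \cite{Agol}.) If $\Gamma$ is a cubulated hyperbolic group and $H$ is a quasiconvex subgroup, then $H$ has a finite index subgroup $H'$ such that $\Gamma/\langle\!\langle H'\rangle\!\rangle$ is hyperbolic.
\end{enumerate}

In (F5) the subgroup $H$ need not be malnormal. A quotient of this form is also constructed in the proof of Theorem A.1 of the appendix to \cite{Agol}, by a sequence of Dehn fillings along subgroups of the successive images of $H$.

Suppose that $G$ has a special geometric action on $X$. The same is then true of every finite index subgroup $G_0$. Let $\Delta_X$ be the crossing graph of $X$: its vertices are the hyperplanes, and two are adjacent if they cross. Let $\Delta_X/G_0$ be the finite simplicial graph whose vertices are the $G_0$-orbits, two being adjacent if they have adjacent representatives.

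Specialness says that for $\lambda(h)=G_0h$ the map $f_\lambda$ is a local isometry. It therefore embeds $X$ as a convex subcomplex of $\Sigma(\Delta_X/G_0)$, and $g\mapsto f_\lambda(go)$ embeds $G_0$ as a quasiconvex subgroup of $W(\Delta_X/G_0)$. This is the Haglund--Wise embedding.

\subsection{Choosing the finite index subgroup}

\begin{theorem}\label{cover}
Let $G$ be a hyperbolic group with a special geometric action on a CAT(0) cube complex $X$. There is a finite index subgroup $G_0$ for which $W(\Delta_X/G_0)$ is hyperbolic if and only if $X$ is 5-large.
\end{theorem}

\pf If $W(\Delta_X/G_0)$ is hyperbolic then $X$, being convex in its Davis complex, is 5-large.

Conversely, suppose that $X$ is 5-large. Put $W=W(\Delta_X)$ and $\Sigma=\Sigma(\Delta_X)$. The group $G$ acts on $W$ by permuting the generators, and we put $\Gamma=W\rtimes G$. We first cubulate $\Gamma$, using a variant of Davis's reflection group trick \cite{Davis}.

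\medskip\noindent\emph{The complex.} For a clique $\sigma$ of $\Delta_X$ let $X_\sigma=\bigcap_{h\in\sigma}N(h)$, with $X_\emptyset=X$. This is a non-empty convex subcomplex of $X$. Define
$$\hat X=\bigcup_{w,\sigma}X_\sigma\times wQ_\sigma\ \subseteq\ X\times\Sigma .$$
The action of $\Gamma$ on $X\times\Sigma$ given on vertices by $(w,g)\cdot(x,u)=(gx,w\,g(u))$ preserves $\hat X$. It is free on the vertex set $X^{(0)}\times W$, with finitely many orbits.

\medskip\noindent\emph{The links.} Identify the vertices of the link of $x$ in $X$ with the hyperplanes $h$ for which $x\in N(h)$. The link of $(x,w)$ in $\hat X$ has two vertices for each such $h$, namely $h'$ in the $X$ direction and $h''$ in the $\Sigma$ direction. In particular $\hat X$ is locally finite.

A cube at $x$ with set of hyperplanes $\tau$ lies in $N(h)$ exactly when $\tau\cup\{h\}$ is a simplex of the link of $x$. Thus $\tau'\cup\sigma''$ is a simplex of the link of $(x,w)$ exactly when $\tau\cup\sigma$ is a simplex of the link of $x$. It follows that the link of $(x,w)$ is flag.

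The vertices $h'$ and $h''$ are adjacent and otherwise have the same neighbours, so they do not both lie on an induced 4-cycle. An induced 4-cycle would therefore project to one in the link of $x$, and there is none.

\medskip\noindent\emph{Simple connectivity.} The part of $\hat X$ lying over $\Sigma^{(1)}$ contains $\hat X^{(1)}$. It is a graph of contractible spaces over $\Sigma^{(1)}$, so its projection to $\Sigma^{(1)}$ is a homotopy equivalence. Since each $X_\sigma$ is non-empty, every square of $\Sigma$ lifts to $\hat X$. Hence $\pi_1(\hat X)$ is a quotient of $\pi_1(\Sigma^{(2)})=1$.

\medskip\noindent\emph{The quotient.} We have shown that $\Gamma$ acts geometrically on the 5-large CAT(0) cube complex $\hat X$. So $\Gamma$ is hyperbolic by (F1). The subgroup $G$ acts cocompactly on the convex subcomplex $X\times\{1\}$, so it is quasiconvex.

By (F5) there is a finite index subgroup $G_0$ of $G$ for which $\Gamma/\langle\!\langle G_0\rangle\!\rangle$ is hyperbolic. Replacing $G_0$ by its normal closure in $G$ does not change this quotient, so assume that $G_0$ is normal in $G$. In the natural presentation of $\Gamma$, killing $G_0$ identifies $s_h$ with $s_{gh}$ for $g\in G_0$. Therefore
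$$\Gamma/\langle\!\langle G_0\rangle\!\rangle\ \cong\ W(\Delta_X/G_0)\rtimes(G/G_0).$$
Thus $W(\Delta_X/G_0)$ has finite index in a hyperbolic group, and is hyperbolic. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{A}: } A quasiconvex subgroup of a hyperbolic right-angled Coxeter group acts geometrically on a convex subcomplex of the Davis complex by (F2), and this subcomplex is 5-large. Conversely, a group acting geometrically on a 5-large complex is hyperbolic by (F1). It has a finite index subgroup whose action is special by (F3), and Theorem \ref{cover} applies to this subgroup. \qed

\subsection{Changing the cube complex}

A 4-cycle of hyperplanes can be removed by declaring that two opposite members cross. The next result says that this is harmless provided only nearby hyperplanes are affected.

\begin{proposition}\label{criterion}
Let a hyperbolic group $G$ act geometrically on a CAT(0) cube complex $X$. Let $\Delta$ be a $G$-invariant graph whose vertices are the hyperplanes of $X$, and assume that
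\begin{enumerate}
\item[(Q1)] crossing hyperplanes are adjacent in $\Delta$;
\item[(Q2)] there is $R$ such that $d(N(h),N(k))\le R$ whenever $h$ and $k$ are adjacent in $\Delta$;
\item[(Q3)] $\Delta$ has no induced 4-cycle.
\end{enumerate}
Then $G$ acts geometrically on a 5-large CAT(0) cube complex.
\end{proposition}

\pf We first show that $\Delta$ has finitely many orbits of cliques. Suppose that geodesic triangles in $X^{(1)}$ are $\delta$-slim, and let $\sigma$ be a non-empty finite clique. Choose $h\in\sigma$ with $N(h)$ furthest from $o$, and let $p$ be the vertex of $N(h)$ nearest to $o$.

Given $k\in\sigma$, let $q$ be the vertex of $N(k)$ nearest to $o$, and take $a\in N(h)$ and $b\in N(k)$ with $d(a,b)\le R$. Since carriers are convex, there are geodesics $[o,a]$ through $p$ and $[o,b]$ through $q$. Some point $p'$ of $[o,b]$ is within $R+\delta$ of $p$. As $d(o,p)\ge d(o,q)$, the point $p'$ is within $R+\delta$ of $[q,b]\subseteq N(k)$. So the carrier of every member of $\sigma$ meets the ball of radius $2(R+\delta)$ about $p$. Since the action is geometric, cliques have bounded size and fall into finitely many orbits.

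By (Q1) we have the map $f=f_\lambda:X\to\Sigma(\Delta)$ with $\lambda(h)=h$. A geodesic in $X$ crosses no hyperplane twice, and a word in distinct generators of $W(\Delta)$ is reduced. Hence $f$ preserves distances between vertices.

Let $G$ act on $W(\Delta)$ by permuting the generators. Then $f(gx)=f(go)\,g(f(x))$, so the formula
$$g\cdot w=f(go)\,g(w)$$
defines an action of $G$ on $\Sigma(\Delta)$ for which $f$ is equivariant. Let $X'$ be the convex hull of $f(X)$. It is $G$-invariant and finite-dimensional, and it is 5-large by (Q3).

Every hyperplane of $X'$ separates two vertices of $f(X)$, so it is dual to the image of an edge of $X$. Parallel edges of $X$ have parallel images. Thus $X'$ has exactly one hyperplane labelled $s_h$ for each hyperplane $h$ of $X$, and this correspondence is equivariant. A maximal cube of $X'$ is determined by the hyperplanes that cross it, and these correspond to a clique of $\Delta$. So $X'$ has finitely many orbits of cubes.

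Finally, if $g$ fixes a vertex $y$ of $X'$ then $d(o,go)=d(f(o),g\cdot f(o))\le 2d(f(o),y)$. Vertex stabilisers are therefore finite. It follows that $X'$ is locally finite and that the action is geometric. \qed

\medskip
To construct $\Delta$ we will transfer the hyperplanes to another space. Suppose that $G$ also acts geometrically on a connected graph $M$ with base vertex $z$. Choose $\rho$ so that every vertex of $X$ is within $\rho$ of $Go$. The \emph{trace} $S_h$ of $h$ is the subgraph of $M$ spanned by the vertices within distance $r$ of
$$\{gz: d(go,N(h))\le\rho\},$$
where $r$ is fixed and large enough to make all traces connected.

We have $S_{gh}=gS_h$, and the traces of crossing hyperplanes have a common vertex. The orbit maps give a quasi-isometry $X\to M$ taking each $N(h)$ to within uniformly bounded Hausdorff distance of $S_h$. So the traces are uniformly quasiconvex, and a bound on $d(S_h,S_k)$ gives a bound on $d(N(h),N(k))$.

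\section{Graphs of HRC groups with cyclic edge groups}

Two non-empty sets of vertices of a CAT(0) cube complex will be said to \emph{touch} unless they are separated by two disjoint hyperplanes, that is, unless they lie in disjoint half-spaces that are not complementary. The hyperplanes separating two touching convex subcomplexes cross pairwise. The distance between such subcomplexes is therefore at most the dimension.

\begin{lemma}\label{touch}
Let $Y_i$ ($i\in\Z/4$) be non-empty sets of vertices in a 5-large CAT(0) cube complex. If $Y_i$ touches $Y_{i+1}$ for all $i$, then $Y_1$ touches $Y_3$ or $Y_2$ touches $Y_4$.
\end{lemma}

\pf Suppose not. Choose half-spaces $H_i\supseteq Y_i$ such that $H_i$ and $H_{i+2}$ are disjoint and not complementary, and let $h_i$ be the hyperplane bounding $H_i$. If $h_1$ and $h_2$ do not cross, one of the following holds.
\begin{enumerate}
\item[(a)] $H_1\subseteq H_2$. Then $Y_1$ does not touch $Y_4$.
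\item[(b)] $H_2\subseteq H_1$. Then $Y_2$ does not touch $Y_3$.
\item[(c)] $H_2$ contains the complement of $H_1$. Then $Y_3\subseteq H_2$, so $Y_3$ does not touch $Y_4$.
\item[(d)] $H_1$ and $H_2$ are disjoint and not complementary. Then $Y_1$ does not touch $Y_2$.
\end{enumerate}
So $h_1$ crosses $h_2$, and by symmetry $h_i$ crosses $h_{i+1}$ for all $i$.

It remains to exclude this grid of hyperplanes, by a familiar argument (cf.\ \cite{Genevois}). A hyperplane separating $h_1$ from $h_3$ crosses $h_2$ and $h_4$. After replacing $h_3$ we may thus assume that $N(h_1)$ meets $N(h_3)$, and similarly that $N(h_2)$ meets $N(h_4)$. The four carriers now have a common vertex, and its link contains an induced 4-cycle. This is a contradiction. \qed

\medskip
The rest of this section proves Theorem \ref{B}. We will enlarge the traces along the lines that carry the edge groups, so that on each line any two of them either meet or are far apart.

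\medskip\noindent\emph{Reductions}\medskip

The vertex groups of a splitting of a hyperbolic group over cyclic subgroups are quasiconvex \cite[Proposition 1.2]{Bowditch}, and hence hyperbolic. By induction we may therefore assume that there is one edge.

If the edge group is trivial, $G$ is virtually a free product of finitely many groups, each acting freely and cocompactly on a 5-large complex. A wedge of the quotient complexes has 5-large universal cover, and Theorem \ref{A} applies. So assume that the edge group is infinite cyclic.

We pass from the Bass--Serre tree to a version of its tree of cylinders \cite{GL}. The edges whose stabilisers lie in a given maximal cyclic subgroup of $G$, if there are any, form a subtree. Replace each such subtree by the cone on its vertices. The result is a bipartite $G$-tree $T$ with finite quotient. We call the old vertices \emph{ordinary} and denote them by $v$. We call the cone points \emph{spines} and denote them by $c$. Each stabiliser $G_c$ is infinite cyclic. As $c$ ranges over the neighbours of $v$, the groups $G_c\cap G_v$ are distinct maximal cyclic subgroups of $G_v$.

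By (F4) and (F3), $G$ is virtually cubulated and its quasiconvex subgroups are separable. By separability and Theorem \ref{A}, we may replace $G$ by a finite index subgroup so that $G$ acts geometrically on a CAT(0) cube complex $X$, and each $G_v$ acts geometrically on a 5-large CAT(0) cube complex $X_v$. The stated properties of $T$ persist. Choose the $X_v$ equivariantly, and let $D$ bound their dimensions.

\medskip\noindent\emph{The graph $M$}\medskip

For each spine $c$ let $Z_c$ be a simplicial line on whose vertices $G_c$ acts simply transitively. For each edge $cv$ of $T$ choose a map $\ell_{cv}$ from the vertices of $Z_c$ to those of $X_v$. Make these choices $G$-equivariantly.

Form $M$ from the disjoint union of the graphs $X_v^{(1)}$ and $Z_c$ by joining each vertex $t$ of $Z_c$ to each $\ell_{cv}(t)$. Then $G$ acts freely and cocompactly on $M$, and there is a natural map $M\to T$. The $X_v$ and $Z_c$ are uniformly quasi-isometrically embedded in $M$, and the $\ell_{cv}$ are uniform quasigeodesics.

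For each vertex $x$ of $X_v$ choose, equivariantly, a vertex $\pi_{cv}(x)$ of $Z_c$ whose image under $\ell_{cv}$ is nearest to $x$. For $Y\subseteq X_v$ let $I_{cv}(Y)$ be the smallest interval of $Z_c$ containing the projections of the vertices of $Y$. There is a constant $K$ such that, for all edges $cv$:
\begin{enumerate}
\item[(P1)] $\pi_{cv}$ is $K$-Lipschitz, and $\pi_{cv}\ell_{cv}$ moves points by at most $K$;
\item[(P2)] if $Y'$ is the convex hull of $Y$, then $I_{cv}(Y')$ lies in the $K$-neighbourhood of $I_{cv}(Y)$;
\item[(P3)] if $c'\neq c$ is adjacent to $v$, then $I_{cv}(\ell_{c'v}(Z_{c'}))$ has length at most $K$;
\item[(P4)] if $Y$ is convex and $d(Y,\ell_{cv}(Z_c))>K$, then $I_{cv}(Y)$ has length at most $K$.
\end{enumerate}
Properties (P1) and (P4) are standard for projections to quasigeodesics in a hyperbolic graph. Property (P3) holds because the edge groups at $v$ form a malnormal family of quasiconvex subgroups with finitely many conjugacy classes. For (P2), note that by (F2) the hull $Y'$ lies uniformly close to the union of the geodesics between points of $Y$. Each such geodesic projects uniformly close to the interval between the projections of its ends.

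Put $E=5K+2K^2$ and fix an integer
$$m>3E+2KD.$$
By separability there is a finite index normal subgroup $G_0$ of $G$ such that each $G_0\cap G_c$ translates $Z_c$ by multiples of $m$. We can therefore \emph{mark} every $m$th vertex of each line $Z_c$, in a $G_0$-invariant way.

\medskip\noindent\emph{Enlarging a trace}\medskip

Let $S$ be the trace in $M$ of a hyperplane of $X$. Let $S^v$ be the convex hull in $X_v$ of $S\cap X_v$; it may be empty. Call a spine $c$ \emph{active} for $S$ if $S$ meets $Z_c$, or if for some neighbour $v$ of $c$ the set $S^v$ comes within $K$ of $\ell_{cv}(Z_c)$.

For active $c$, let $R_c(S)$ be the smallest interval of $Z_c$ whose endpoints, if any, are marked, and which contains $S\cap Z_c$ and $I_{cv}(S^v)$ for every neighbour $v$ of $c$. This interval is non-empty.

Let $T(S)$ be the union of the image of $S$ in $T$ and the closed stars of the active spines. Since $S$ is connected, $T(S)$ is a subtree. Its spines are exactly the active ones. For an ordinary vertex $v$ of $T(S)$, let $Y_v(S)$ be the convex hull in $X_v$ of $S^v$ together with the sets $\ell_{cv}(R_c(S))$, where $c$ ranges over the active neighbours of $v$.

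\begin{lemma}\label{tidy}
Let $v$ be an ordinary vertex of $T(S)$ and let $c$ be a neighbour of $v$ in $T$.
\begin{enumerate}
\item[(a)] If $c$ is active, $I_{cv}(Y_v(S))$ lies in the $E$-neighbourhood of $R_c(S)$.
\item[(b)] If $c$ is not active, $I_{cv}(Y_v(S))$ has length at most $E$.
\item[(c)] $Y_v(S)$ lies in a neighbourhood of $S$ in $M$ whose radius is independent of $S$ and $v$.
\end{enumerate}
\end{lemma}

\pf Suppose first that $S^v\neq\emptyset$. We claim that $S^v$ comes within $K$ of $\ell_{c'v}(Z_{c'})$ for every active neighbour $c'$ of $v$. If $S$ meets $Z_{c'}$ then, being connected, it contains an edge from $Z_{c'}$ to $X_v$, and the claim holds. Otherwise $v$ is the only neighbour of $c'$ in the image of $S$, and the claim is the definition of an active spine.

By (P1) and (P3), for active $c'\neq c$ the set $\ell_{c'v}(Z_{c'})$ projects into the $(K+K^2)$-neighbourhood of $I_{cv}(S^v)$. If $c$ is active, then $I_{cv}(S^v)\subseteq R_c(S)$, and $\ell_{cv}(R_c(S))$ projects into the $K$-neighbourhood of $R_c(S)$. So (a) follows from (P2). If $c$ is not active, then (P4) and (P2) bound the length in (b) by $K+2(2K+K^2)=E$.

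Now suppose that $S^v=\emptyset$. Each active spine is in the image of $S$ or adjacent to it, and this image is a subtree not containing $v$. So $v$ has exactly one active neighbour $c'$, and $Y_v(S)$ is the convex hull of $\ell_{c'v}(R_{c'}(S))$. Parts (a) and (b) follow from (P1)--(P3).

For (c), recall that the traces are uniformly quasiconvex and that geodesics of $X_v$ are uniform quasigeodesics of $M$. By (F2), the convex hull in $X_v$ of a set lying boundedly close to $S$ again lies boundedly close to $S$. This applies in particular to every $S^v$.

If $c$ is active, some vertex $t$ of $Z_c$ is boundedly close to $S$. For a neighbour $u$ of $c$ and a vertex $x$ of $S^u$, a geodesic from $x$ to $\ell_{cu}(t)$ passes boundedly close to $\ell_{cu}\pi_{cu}(x)$. So $\pi_{cu}(x)$ is boundedly close to $S$. By quasiconvexity the same holds for all of $R_c(S)$, with a bound that also depends on $m$. Taking convex hulls once more gives (c). \qed

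\medskip\noindent\emph{The graph $\Delta$}\medskip

Say that traces $S$ and $S'$ are \emph{linked} if $Y_v(S)$ touches $Y_v(S')$ for some ordinary vertex $v$ of $T(S)\cap T(S')$. Disjoint intervals with marked endpoints are at least $m$ apart, which gives the following.
\begin{enumerate}
\item[$(*)$] If $c$ is active for $S$ and $S'$, and $d(R_c(S),R_c(S'))<m$, then $Y_v(S)\cap Y_v(S')\neq\emptyset$ for every neighbour $v$ of $c$.
\end{enumerate}

\begin{lemma}\label{spread}
If $S$ and $S'$ are linked, then $Y_v(S)$ touches $Y_v(S')$ for every ordinary vertex $v$ of $T(S)\cap T(S')$.
\end{lemma}

\pf Suppose that they touch at $v$, and let $c$ be a neighbour of $v$ in $T(S)\cap T(S')$. The sets $Y_v(S)$ and $Y_v(S')$ are at most $D$ apart. By (P1) and Lemma \ref{tidy}(a),
$$d(R_c(S),R_c(S'))\le 2E+KD<m.$$
By $(*)$ they touch at every neighbour of $c$. The result follows since $T(S)\cap T(S')$ is connected. \qed

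\medskip\noindent\textbf{Proof of Theorem \ref{B}: } Join two distinct hyperplanes of $X$ in $\Delta$ if their traces are linked. This graph is $G_0$-invariant. Traces with a common vertex are linked, so (Q1) holds. Lemma \ref{tidy}(c) gives (Q2).

For (Q3), let $S_i$ ($i\in\Z/4$) be traces with $S_i$ linked to $S_{i+1}$ for all $i$. We must show that $S_1$ is linked to $S_3$ or $S_2$ to $S_4$. Put $T_i=T(S_i)$, so that $T_i$ meets $T_{i+1}$. If $T_1$ and $T_3$ are disjoint, then $T_2$ and $T_4$ both contain the path between them. After relabelling we may thus assume that $T_1\cap T_3\neq\emptyset$. By the Helly property, $T_1\cap T_3$ meets both $T_2$ and $T_4$.

Suppose that $T_2$ meets $T_4$. Then all four subtrees have a common vertex $v$. We may take $v$ to be ordinary, since each $T_i$ contains the stars of its spines. By Lemma \ref{spread}, $Y_v(S_i)$ touches $Y_v(S_{i+1})$ for all $i$. Lemma \ref{touch} now gives the required conclusion.

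Suppose instead that $T_2$ and $T_4$ are disjoint. The path from $T_2$ to $T_4$ lies in $T_1\cap T_3$. Its first vertex $v$ is ordinary, since $T_2$ contains the stars of its spines. Its second vertex is a spine $c$ that is active for $S_1$ and $S_3$ but not for $S_2$. By Lemma \ref{spread}, $Y_v(S_2)$ touches both $Y_v(S_1)$ and $Y_v(S_3)$. Lemma \ref{tidy}(a), (b) and (P1) give
$$d(R_c(S_1),R_c(S_3))\le E+KD+E+KD+E<m.$$
So $S_1$ and $S_3$ are linked, by $(*)$.

By Proposition \ref{criterion}, $G_0$ acts geometrically on a 5-large CAT(0) cube complex. Hence $G$ is HRC by Theorem \ref{A}. \qed

\section{Cubulated 9-systolic groups}

A connected, simply connected simplicial complex is \emph{$k$-systolic} ($k\ge6$) if its links are flag and have no induced cycles of length $l$ with $4\le l<k$. A group is $k$-systolic if it acts geometrically on such a complex. These complexes are flag, and are hyperbolic if $k\ge7$ \cite{JS}. A full subcomplex is \emph{convex} if it contains every geodesic edge path between its vertices.

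We need the following theorem of Haglund and \'Swi\c{a}tkowski \cite[\S5]{HS}: in a 7-systolic complex, every combinatorial ball of sufficiently large radius about a connected quasiconvex subcomplex is convex.

The next lemma plays the role of Lemma \ref{touch}. Its proof uses the method of minimal diagrams, as in \cite{JS}.

\begin{lemma}\label{quad}
Let $Y_i$ ($i\in\Z/4$) be non-empty convex subcomplexes of a 9-systolic complex $Z$, with $d(Y_i,Y_{i+1})\le1$ for all $i$. Then $d(Y_1,Y_3)\le1$ or $d(Y_2,Y_4)\le1$.
\end{lemma}

\pf Suppose not. By a \emph{diagram} we mean a simplicial complex $\Omega$ homeomorphic to a disc, a simplicial map $\phi:\Omega\to Z$ (which may collapse simplices), and a partition of the boundary vertices into four non-empty consecutive arcs $P_i$ with $\phi(P_i)\subseteq Y_i$. Diagrams exist because the $Y_i$ are connected and $Z$ is simply connected.

Take a diagram with as few vertices as possible, and let $t(x)$ be the number of triangles containing the vertex $x$. By assumption, no edge of $\Omega$ joins $P_i$ to $P_{i+2}$.

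\smallskip
(1) \emph{Every 3-cycle of $\Omega$ bounds a triangle.} Otherwise, since $Z$ is flag, the disc that it bounds could be replaced by a single triangle.

\smallskip
(2) \emph{No interior edge has both ends on the boundary.} The ends of such an edge would lie in some $P_i\cup P_{i+1}$. The edge would cut off a disc with all its boundary vertices in $P_i\cup P_{i+1}$, and removing this disc would leave a smaller diagram.

As there are at least four boundary vertices, it follows that $\Omega$ has an interior vertex, and that $t(x)\ge2$ for every boundary vertex $x$.

\smallskip
(3) \emph{If $x$ is an interior vertex then $t(x)\ge9$.} Suppose that the link of $x$ is a polygon with at most 8 sides. By (1), none of its diagonals is an edge of $\Omega$. We show that it can be triangulated by diagonals whose ends have equal or adjacent images. Since $Z$ is flag, this allows $x$ to be removed.

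If some vertex of the polygon has image $\phi(x)$, use the diagonals from that vertex. Otherwise the polygon maps to the link of $\phi(x)$, which has no induced cycle of length between 4 and 8. So unless the polygon is a triangle, two of its non-consecutive vertices have equal or adjacent images. Cut along the diagonal joining them and repeat.

\smallskip
(4) \emph{If $x\in P_i$ and $t(x)=2$, then $x$ is an end of $P_i$.} Suppose that both boundary neighbours $x^-,x^+$ of $x$ lie in $P_i$. The triangles at $x$ are $x^-xy$ and $xx^+y$ for some $y$. By (2), $y$ is an interior vertex and $x^-x^+$ is not an edge.

If $\phi(x^-)$ and $\phi(x^+)$ are equal or adjacent, replace the two triangles by $x^-x^+y$. If not, then $\phi(y)\in Y_i$ by convexity, and we delete the two triangles and put $y$ in $P_i$ in place of $x$. In both cases we obtain a smaller diagram.

\smallskip
By (4), at most eight boundary vertices have $t(x)=2$. Euler's formula now gives
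$$6=\sum_{x\ \mathrm{interior}}(6-t(x))+\sum_{x\in\partial\Omega}(3-t(x))\le-3+8,$$
a contradiction. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{C}: } Let $G$ act geometrically on a CAT(0) cube complex $X$ and on a 9-systolic complex $Z$. Then $G$ is hyperbolic. Take traces in $M=Z^{(1)}$, and let $Y_h$ be the smallest convex subcomplex of $Z$ containing $S_h$. By the theorem of Haglund and \'Swi\c{a}tkowski, $Y_h$ lies in a bounded neighbourhood of $S_h$. The bound is uniform because there are finitely many orbits of hyperplanes.

Join distinct hyperplanes $h$ and $k$ in $\Delta$ if $d(Y_h,Y_k)\le1$. This graph is $G$-invariant and satisfies (Q1) and (Q2), and Lemma \ref{quad} gives (Q3). The result follows from Proposition \ref{criterion} and Theorem \ref{A}. \qed

\section{Some classes of HRC groups}

\begin{corollary}
The following groups are HRC:
\begin{enumerate}
\item[(a)] hyperbolic fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups;
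\item[(b)] hyperbolic groups acting freely by isometries on $\R^n$-trees, and in particular hyperbolic limit groups;
\item[(c)] hyperbolic groups with a free affine action on a $\Z^n$-tree that reverses the orientation of no line.
\end{enumerate}
\end{corollary}

\pf All these groups are torsion-free. Trees are 5-large, so finitely generated free groups are HRC, and (a) follows from Theorem \ref{B}. Note that (a) includes the hyperbolic surface groups.

By Guirardel \cite{Guirardel}, limit groups act freely on $\R^n$-trees, and every finitely generated group that does so is built from free abelian groups and surface groups by finitely many free products, amalgams and HNN extensions over cyclic subgroups. If the final group is hyperbolic, so are the groups at every stage. Thus (b) follows from Theorem \ref{B} by induction.

For (c), the group is free if $n=1$. If $n>1$, O Rourke \cite[\S\S2, 4]{ORourke} shows that it splits as a finite graph of groups with nilpotent edge groups, whose vertex groups have actions of the same kind on $\Z^{n-1}$-trees. Nilpotent subgroups of a torsion-free hyperbolic group are cyclic, so Theorem \ref{B} and induction apply again. \qed

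\begin{corollary}
The following groups act geometrically on 5-large CAT(0) cube complexes, and are HRC:
\begin{enumerate}
\item[(a)] groups with a finite $C'(1/8)$ presentation;
\item[(b)] one-relator groups $\langle x_1,\dots,x_r\mid w^n\rangle$ with $n\ge5$;
\item[(c)] random groups at density less than $1/9$, with probability tending to 1.
\end{enumerate}
\end{corollary}

\pf These groups have finite $C(9)$ presentations. This is immediate in case (a), and is proved in \cite{Pride} for (b) and in \cite{OW} for (c). A group acting geometrically on a simply connected $C(p)$ complex, $p\ge6$, is $p$-systolic \cite[Theorem F]{OP}. The groups are cubulated by \cite{WiseSC}, \cite{LW} and \cite{OW} respectively. Now apply Theorem \ref{C}. \qed

\medskip
The passage to a finite index subgroup cannot be omitted from Theorem \ref{B}. The group
$$\langle x,y,t\mid txt^{-1}=[x,y]\rangle$$
is hyperbolic by \cite{BF}, and hence HRC, but it is not residually nilpotent \cite[\S5]{ORourke}. A finitely generated right-angled Coxeter group is residually a finite 2-group, since its faithful integral reflection representation is trivial modulo 2. So this group does not itself embed in any right-angled Coxeter group.

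\end{document}
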